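\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{Th}[prop]{Theorem}
\newtheorem{corol}[prop]{Corollary}
\newtheorem*{conj}{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathcal P}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\bf PERVERSE SHEAVES ON A KAC--MOODY GROUP AND GRAPH PRODUCTS OF LANGLANDS DUAL GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The Satake isomorphism describes the spherical Hecke algebra of a split $p$-adic group as the character ring of the dual group $G^\vee$. Lusztig \cite{Lu1} found that it takes the Kazhdan--Lusztig basis to the irreducible characters. Ginzburg \cite[Theorem 1.4.1]{Gi} lifted this to an equivalence of tensor categories
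\[
\PP(\Gr)\simeq\Rep(G^\vee), \tag{0.1}
\]
where $\PP(\Gr)$ consists of the semisimple equivariant perverse sheaves on the affine Grassmannian. The equivalence has since been extended to arbitrary coefficients \cite{MV}, to derived categories \cite{BF} and to ramified groups \cite{Zh,Ri}. In all these results the sheaves live on a loop group.

The left side of (0.1), however, can be defined without loops. The components of $\Gr$ are partial flag varieties $G/P$ of an affine Kac--Moody group, and $P$ is singled out among the parabolic subgroups of finite type by the condition that $\dim P/B$ be maximal. This condition makes sense for any Kac--Moody group $G$. By Lusztig's bound for the structure constants of the Hecke algebra, proved recently in general \cite{CH,OB}, it implies that the semisimple $P$-equivariant perverse sheaves on $G/P$ form a tensor category $\PP(G/P)$. One is thus led to ask for the right side of (0.1) when $G$ is of indefinite type. Convolution is no longer commutative, so the answer cannot be a group.

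Our main result (Theorem 1.5.1) gives the answer under a hypothesis (H) on the Dynkin diagram. The hypothesis holds, for instance, if every connected subdiagram without infinite bonds is of finite or affine type.

\smallskip
{\em There is an equivalence of tensor categories $\PP(G/P)\simeq\Rep(G^\vee_P)$. Here $G^\vee_P$ is an explicit quotient of a graph product of quantum groups. The factors of the product are Langlands dual groups attached to affine subdiagrams, and free quantum groups attached to the remaining indecomposable Schubert varieties. Two factors commute if their subdiagrams are orthogonal, and there are no other relations.}
\smallskip

For a loop group there is a single factor, and one gets (0.1). We use this case in the proof and do not reprove it. We have not been able to remove (H), which excludes for example $E_{10}$; see n.~1.6.

The closest published results we know are the following. In the language of Soergel bimodules, Elias \cite{El} treated rank two, and Elias and Libedinsky \cite{EL} treated diagrams in which any two nodes are joined by an infinite bond. Only Temperley--Lieb categories occur there. Xie \cite{Xie} computed the Grothendieck ring for complete Coxeter graphs, and the factorization into indecomposable elements used below appears in his work. Graph products of quantum groups are due to Caspers and Fima \cite{CF}. Our problem is different from that of \cite{BrF}, where it is the dual group that is a Kac--Moody group.

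Chapter 1 contains the definitions and statements. In chapter 2 we show that every constituent of a convolution comes from an affine subdiagram, up to a cancellation. Chapter 3 is the main step: it finds all relations among the indecomposable Schubert varieties. The equivalence is constructed in chapter 4.

\bigskip
\centerline{\bf Table of Contents}
\smallskip
{\sc
1. Main results

2. Triangles in the building

3. Common multiples of atoms

4. Construction of the equivalence}

\section{Main results}

\subsection{Special subsets}
Let $G$ be the complex Kac--Moody group \cite{Ku} of a generalized Cartan matrix $(a_{st})_{s,t\in S}$, with Borel subgroup $B$ and Weyl group $W$. Let $m_{st}$ be the order of $st$. Thus $m_{st}=\infty$ (an {\em infinite bond}) iff $a_{st}a_{ts}\ge4$ and $s\neq t$. We write $x\cdot y$ for a product in $W$ in which lengths add, and call $x$ a {\em prefix} of it.

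For $A\subset S$ let $W_A$ and $P_A$ be the parabolic subgroups, and put $A^\perp=\{s\mid m_{st}=2\text{ for all }t\in A\}$. Subsets $A,A'$ are {\em orthogonal} if $A'\subset A^\perp$. A subset $A$ is {\em 2-spherical} if it has no infinite bonds. A subset $J$ is {\em spherical} if $W_J$ is finite, and then $w_J$ is its longest element. Put
\[
N=\max\{\ell(w_J)\mid J\text{ spherical}\},
\]
and call $J$ {\em special} if $\ell(w_J)=N$. For an affine diagram the special subsets correspond to the special vertices of the alcove. Our hypothesis is:

\begin{itemize}
\item[(H)] {\em If a 2-spherical subset of $S$ contains a special subset, then all its connected components are of finite or affine type.}
\end{itemize}

\subsection{The categories $\PP(I,J)$}
Let $I,J$ be special. Let $\Lambda(I,J)\subset W$ be the set of longest representatives of the double cosets $W_I\backslash W/W_J$, and let $\Lambda$ be the union of these sets. Descent sets are spherical. Hence $I$ and $J$ are exactly the left and right descent sets of any $\lambda\in\Lambda(I,J)$; we call them its source and target. Write $\bar\lambda=\lambda^{-1}$.

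The orbit $P_I\lambda P_J/P_J$ has dimension $|\lambda|:=\ell(\lambda)-N$. Let $IC_\lambda$ be the intersection cohomology complex of its closure, with complex coefficients. Let $\PP(I,J)$ be the category of finite direct sums of the $IC_\lambda$, viewed as $P_I$-equivariant perverse sheaves on $G/P_J$. Convolution is defined as in \cite[\S3.1]{Gi}. The following is a consequence of known results, recalled in chapter 2.

\begin{prop}\label{basic}
Let $\lambda\in\Lambda(I,J)$ and $\mu\in\Lambda(J,K)$.

{\rm(i)} $IC_\lambda*IC_\mu\in\PP(I,K)$. The object $IC_{\bar\lambda}$ is both a left and a right dual of $IC_\lambda$.

{\rm(ii)} The element $\lambda\circ\mu:=\lambda w_J\mu$ lies in $\Lambda(I,K)$, and $|\lambda\circ\mu|=|\lambda|+|\mu|$. The sheaf $IC_{\lambda\circ\mu}$ occurs exactly once in $IC_\lambda*IC_\mu$.
\end{prop}

The operation $\circ$ is associative and cancellative, and its units are the $w_J$. For an affine diagram it is the addition of dominant coweights.

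\subsection{Atoms and colours}
Let $S(\lambda)$ be the set of letters in a reduced word for $\lambda\in\Lambda(I,J)$. Write $S(\lambda)=A(\lambda)\sqcup K$, where $K$ is the union of the components of finite type. Since $I\cup K$ and $J\cup K$ are spherical, $K\subset I\cap J$. Hence
\[
\lambda=\lambda^\circ w_K,\qquad\lambda^\circ\in W_{A(\lambda)}.
\]
An {\em atom} is a non-unit of $\Lambda$ which is not a composite of two non-units. Every non-unit is a composite of atoms. For an atom $\xi$ the set $A(\xi)$ is connected, since otherwise $\xi$ would factor along its components.

Call a connected subset $A$ of infinite type {\em admissible} if $A\cup A^\perp$ contains a special subset. Such a special subset has the form $I\sqcup K$, where $I$ is special in $A$ and $K\subset A^\perp$. It stays special if $I$ is replaced by another special subset $J$ of $A$. Let $\Lambda_A$ and $\PP_A$ denote the above objects for the diagram $A$. The inclusion of flag varieties gives a fully faithful functor
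\[
\PP_A(I,J)\to\PP(I\cup K,J\cup K),\qquad IC_\lambda\mapsto IC_{\lambda w_K}, \tag{1.3}
\]
compatible with convolution. We introduce two kinds of {\em colours} $c$, each with an admissible subset $A_c$.

\begin{itemize}
\item An {\em affine colour} is an admissible subset $A_c$ of affine type with at least three nodes.
\item A {\em free colour} is a set $\{\xi,\bar\xi\}$, where $\xi$ is an atom of $\Lambda_{A_c}$ with $S(\xi)=A_c$, and $A_c$ is any other admissible subset.
\end{itemize}

Each atom $\xi$ of $\Lambda$ has a colour, determined by $\xi^\circ$. There may be countably many colours. Colours, or atoms, are called {\em orthogonal} if their subsets $A_c$ are orthogonal.

\subsection{The dual quantum group}
To a colour $c$ we attach a Hopf algebra $H_c$. For special subsets $I,J$ of $A_c$ we also define a full subcategory $\Rep_c(I,J)$ of finite-dimensional $H_c$-comodules.

{\em Affine colours.} Take the simple adjoint group whose affine Weyl group is $W_{A_c}$. Let $G_c^\vee$ be its Langlands dual, and put $H_c=\C[G^\vee_c]$. The special subsets of $A_c$ form a torsor over the character group of the centre of $G_c^\vee$. Let $\Rep_c(I,J)$ consist of the representations whose central character takes $I$ to $J$. Its simple objects are labelled by their highest weights, that is, by $\Lambda_{A_c}(I,J)$.

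{\em Free colours.} Let $c=\{\xi,\bar\xi\}$. Choose evaluations and coevaluations for the two dualities between $IC_\xi$ and $IC_{\bar\xi}$, the same for both if $\xi=\bar\xi$. They give scalars
\[
1\to IC_\xi*IC_{\bar\xi}\to1,\qquad 1\to IC_{\bar\xi}*IC_\xi\to1 .
\]
These are non-zero, because the unit occurs once in each of the middle terms. After rescaling one of the dualities we may assume that they have a common value $d$. Put $n=\dim H^\bullet(IC_\xi)\ge2$, and choose $q\in\C^*$ with $q+q^{-1}+n-2=d$.

(a) Suppose that $\xi=\bar\xi$, or that the source and target of $\xi$ differ. Then $H_c$ is generated by the entries of an $n\times n$ matrix $u$, with relations
\[
u^tEu=E,\quad uE^{-1}u^t=E^{-1},\qquad E=\begin{pmatrix}0&1\\ q&0\end{pmatrix}\oplus 1_{n-2}.
\]
This is a free orthogonal quantum group \cite{DL,Bi1}.

(b) Otherwise $H_c$ is generated by the entries of two matrices $u,\bar u$, with relations
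\[
\bar u^tu=u\bar u^t=1,\quad u^tF\bar u=F,\quad\bar uF^{-1}u^t=F^{-1},\qquad F=\mathrm{diag}(q,q^{-1},1,\dots,1).
\]
This is a free unitary quantum group \cite{Ba,Bi2}.

Assign to $\xi$ the comodule $u$, and to $\bar\xi$ the comodule $u$ in case (a) and $\bar u$ in case (b). Let $\Rep_c(I,J)$ be generated, under sums and summands, by the tensor products assigned to composable words in $\xi,\bar\xi$ leading from $I$ to $J$. We shall see in n.~4.2 that $H_c$ is cosemisimple, and that the simple objects of $\Rep_c(I,J)$ are labelled by the composites of these words.

Now define $\C[G^\vee]$ to be the {\em graph product} of the $H_c$:
\[
\C[G^\vee]=\Bigl(\mathop{\ast}_c H_c\Bigr)\Big/\bigl([H_c,H_{c'}]\ :\ c,c'\text{ orthogonal}\bigr).
\]
It is a Hopf algebra. We write $\Rep(G^\vee)$ for its finite-dimensional comodules.

\subsection{The equivalence}
Let $I,J$ be special in $S$. A {\em letter} of colour $c$ from $I$ to $J$ is an object of $\Rep_c(I\cap A_c,J\cap A_c)$. Here we require that $I\setminus A_c=J\setminus A_c\subset A_c^\perp$. By (1.3), a simple letter has a label in $\Lambda(I,J)$.

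A {\em path} is a sequence of letters, each starting where the previous one ends. A {\em shuffle} interchanges two adjacent letters of orthogonal colours. A {\em merger} replaces two adjacent letters of the same colour by their tensor product. Both operations take paths to paths. A path is {\em reduced} if its letters are simple and non-trivial, and no sequence of shuffles brings two letters of the same colour together.

Let $\Rep(I,J)\subset\Rep(G^\vee)$ be generated, under sums and summands, by the tensor products along paths from $I$ to $J$. The matrix coefficients of the objects of $\Rep(J,J)$ span a Hopf subalgebra $\C[G_J^\vee]\subset\C[G^\vee]$.

\begin{Th}\label{main}
Assume {\rm(H)}.

{\rm(i)} There are equivalences $\Rep(I,J)\simeq\PP(I,J)$, for all special $I$ and $J$, which take tensor product to convolution, compatibly with the associativity constraints. In particular, there is an equivalence of tensor categories
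\[
\PP(J,J)\simeq\Rep(G^\vee_J).
\]

{\rm(ii)} The simple objects correspond bijectively to reduced paths up to shuffles. The path with labels $\lambda_1,\dots,\lambda_k$ corresponds to $IC_{\lambda_1\circ\cdots\circ\lambda_k}$.

{\rm(iii)} The hypercohomology functors on the $\PP(I,J)$ are all isomorphic to the forgetful functors if and only if the groups $W_J$, for $J$ special, all have the same order.
\end{Th}

The isomorphism in (iii) is not canonical, since the $H_c$ depend on choices.

\subsection{Examples and a conjecture}
(1) Let $S$ be untwisted affine with at least three nodes. There is one colour, and the varieties $G/P_J$ are the components of the affine Grassmannian of the adjoint group. The theorem becomes (0.1).

(2) Let $m_{st}=\infty$ for all $s\ne t$. Then $N=1$ and the atoms are the elements $st$. Thus $G^\vee$ is a free product of quantum $SL_2$'s, one for each pair of nodes, in agreement with \cite{El,EL}. For $A_1^{(1)}$ one may take $d=-2$, which gives $SL_2$.

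(3) Every right-angled diagram, i.e.\ one with $m_{st}\in\{2,\infty\}$ for $s\neq t$, satisfies both (H) and the condition in (iii).

(4) Let $\Gamma$ be any finite graph, with a simply connected simple group of rank at least $2$ at each vertex. Take the disjoint union of the affine diagrams of the dual groups. Join two affine nodes by an infinite bond whenever the vertices are not adjacent in $\Gamma$. Then (H) holds, and the affine colours generate the graph product of the given groups along $\Gamma$.

\begin{conj}
Theorem \ref{main} holds without hypothesis {\rm(H)}.
\end{conj}

We use (H) only to prove Proposition \ref{core}. The conjecture would therefore follow from that proposition for arbitrary $S$.

\section{Triangles in the building}

\subsection{}
Let $T_w$ be the basis of the Hecke algebra with $T_s^2=1+(v-v^{-1})T_s$, and write $T_xT_y=\sum f_{x,y,z}T_z$. We call points of $G/B$ chambers, and write $\delta(C,C')\in W$ for their relative position.

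Fix $C_1,C_3$ with $\delta(C_1,C_3)=z$. Consider the variety of chambers $C_2$ with $\delta(C_1,C_2)=x$ and $\delta(C_2,C_3)=y$. By following a gallery of type $y$ one partitions it into pieces $(\C^*)^m\times\C^k$ with $m+2k=\ell(x)+\ell(y)-\ell(z)$. Moreover $f_{x,y,z}$ is the sum of $(v-v^{-1})^m$ over the pieces; cf.\ \cite{Cu}. Hence the dimension of this variety is
\[
\tfrac12\bigl(\ell(x)+\ell(y)-\ell(z)+\deg f_{x,y,z}\bigr). \tag{2.1}
\]

We use two known theorems.

\smallskip
{\bf The bound.} {\em For any Coxeter system of finite rank, $\deg f_{x,y,z}\le N$.}

This is \cite[Conjecture 13.4]{Lu3}. It was proved for affine Weyl groups in \cite{Lu2}. The existence of some bound is due to Chen and Hu \cite{CH}, and the stated bound is proved in \cite{OB}.

\smallskip
{\bf The lowest cell} (Shi \cite{Sh}, Xi \cite{Xi}). {\em Consider an extended affine Weyl group with finite Weyl group $W_0$, and suppose $\deg f_{x,y,z}=N$. Then
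\[
x=g_1\cdot x'\cdot g_2^{-1},\qquad y=g_2\cdot y'\cdot g_3^{-1},\qquad z=g_1\cdot z'\cdot g_3^{-1}, \tag{2.2}
\]
where $x',y',z'$ are longest in their $W_0$-double cosets and $\deg f_{x',y',z'}=N$.}

\smallskip
Suppose $x,y,z$ lie in the non-extended group. Moving elements of length zero from the $g_i$ into $x',y',z'$, we get (2.2) inside that group, with
\[
x'\in\Lambda(J_1,J_2),\qquad y'\in\Lambda(J_2,J_3),\qquad z'\in\Lambda(J_1,J_3) \tag{2.3}
\]
for some special $J_i$. The same conclusion holds for a finite Weyl group. Indeed, there $\deg f_{x,y,z}\le\min(\ell(x),\ell(y),\ell(z))$ forces $x,y,z$ to be the longest element.

\subsection{}
The following lemma holds for any $S$.

\begin{lemma}\label{tree}
If $f_{x,y,z}\ne0$, there are a 2-spherical subset $A$ and a factorization {\rm(2.2)} with $x',y',z'\in W_A$ and $\deg f_{x,y,z}\le\deg f_{x',y',z'}$.
\end{lemma}

\begin{proof}
Let $C_1,C_2,C_3$ be chambers, and suppose $m_{st}=\infty$. Then $G$ is the amalgam of $P_{S\setminus s}$ and $P_{S\setminus t}$ over $P_{S\setminus\{s,t\}}$; cf.\ \cite[II.1.7]{Se}. The vertices of its Bass--Serre tree are the residues of types $S\setminus s$ and $S\setminus t$. Each chamber determines an edge, and a gallery traces out a connected subgraph.

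The edges of $C_i$ and $C_j$ span a subtree. These three subtrees meet pairwise, so they have a common vertex $R$. Every gallery from $C_i$ to $C_j$ contains a chamber of $R$. Let $C_i'$ be the projection of $C_i$ to $R$. By the gate property of projections,
\[
\delta(C_i,C_j)=\delta(C_i,C_i')\cdot\delta(C_i',C_j')\cdot\delta(C_j',C_j)\qquad(i\ne j).
\]
Repeating the argument inside $R$, we obtain the same formula with all $C_i'$ in one residue of a 2-spherical type $A$.

Fix $C_1$. Let $Z(x,y,z)$ be the variety of pairs $(C_2,C_3)$ in the relative positions of n.~2.1. By (2.1),
\[
2\dim Z(x,y,z)=\ell(x)+\ell(y)+\ell(z)+\deg f_{x,y,z}.
\]
There are finitely many factorizations (2.2). For each, the tuples $(C_1',C_2',C_3',C_2,C_3)$ with $\delta(C_i,C_i')=g_i$ and with the $C'_i$ in positions $x',y',z'$ form a variety of dimension $\sum\ell(g_i)+\dim Z(x',y',z')$. We have shown that those with $x',y',z'$ in a 2-spherical $W_A$ cover $Z(x,y,z)$. One of them has dimension at least $\dim Z(x,y,z)$, which is the required inequality.
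\end{proof}

\noindent{\bf Remark.} If every connected 2-spherical subset is of finite or affine type, the lemma reduces the bound to \cite{Lu2}. In that case we do not need \cite{CH,OB}.

\subsection{Proof of Proposition \ref{basic}}
Let $J$ be special, and suppose that the products $x\cdot w_J$ and $w_J\cdot y$ are reduced. We claim that
\[
x\cdot w_J\cdot y\ \text{ is reduced.} \tag{2.4}
\]
Indeed, $T_{xw_J}T_{w_Jy}=T_xT_{w_J}^2T_y$, and the coefficient of $T_{w_J}$ in $T_{w_J}^2$ is monic of degree $N$. If (2.4) failed, $T_{xw_J}T_y$ would have a coefficient of positive degree. All coefficients are polynomials in $v-v^{-1}$ with non-negative coefficients, so this would contradict the bound.

Applying (2.4) to $sx$, we see that $xw_Jy$ and $xw_J$ have the same left descent set. The same holds on the right. This gives the first assertion of (ii). The computation also shows that $f_{\lambda,\mu,\lambda\circ\mu}$ is monic of degree $N$.

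By the Decomposition theorem, $IC_\lambda*IC_\mu$ is a sum of shifts of the $IC_\nu$. The graded multiplicity of $IC_\nu$ is the Kazhdan--Lusztig structure constant $h_{\lambda,\mu,\nu}$ divided by $\sum_{w\in W_J}v^{2\ell(w)-N}$. The Kazhdan--Lusztig basis is congruent to $\{T_w\}$ modulo $v^{-1}$. Hence $\deg h_{\lambda,\mu,\nu}\le N$, and $h_{\lambda,\mu,\nu}$ and $f_{\lambda,\mu,\nu}$ have the same coefficient of $v^N$. The graded multiplicity thus has degree $\le0$. It is invariant under $v\mapsto v^{-1}$, so it is a constant:
\[
[IC_\lambda*IC_\mu:IC_\nu]=\text{coefficient of $v^N$ in }f_{\lambda,\mu,\nu}. \tag{2.5}
\]
This proves perversity and completes (ii). The assertion about duals is standard; cf.\ \cite[\S2.4]{Gi}. Each $IC_\lambda$ is a summand of a composite of direct and inverse images along smooth proper projections between partial flag varieties, and these functors are biadjoint up to shift. \qed

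\smallskip
Write $[a,b]\in\Lambda$ for the relative position of points of the varieties $G/P_J$ with $J$ special. Fix $a,b$ with $[a,b]=\nu$, and put $F^\nu_{\lambda\mu}=\{p\mid[a,p]=\lambda,\ [p,b]=\mu\}$. Applying (2.1) to generic chambers over $a$ and $b$, we find
\[
\dim F^\nu_{\lambda\mu}\le\tfrac12(|\lambda|+|\mu|-|\nu|),\quad\text{with equality iff }IC_\nu\subset IC_\lambda*IC_\mu. \tag{2.6}
\]

We say that $\kappa$ {\em divides} $\lambda$ if $\lambda=\kappa\circ\rho$ for some $\rho\in\Lambda$. By the statement on descent sets, this holds iff $\kappa$ is a prefix of $\lambda$.

\subsection{}
From now on we assume (H).

\begin{prop}\label{core}
Suppose $IC_\nu\subset IC_\lambda*IC_\mu$. Then there are factorizations in $\Lambda$
\[
\lambda=\kappa_1\circ\lambda'\circ\bar\kappa_2,\qquad\mu=\kappa_2\circ\mu'\circ\bar\kappa_3,\qquad\nu=\kappa_1\circ\nu'\circ\bar\kappa_3
\]
such that $IC_{\nu'}\subset IC_{\lambda'}*IC_{\mu'}$ and $\lambda',\mu',\nu'\in W_A$, where $A$ is a 2-spherical subset with components of finite or affine type.
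\end{prop}

\begin{proof}
By (2.5), $\deg f_{\lambda,\mu,\nu}=N$. Lemma \ref{tree} gives a triple in $W_A$ whose structure constant has degree $N$. By the bound for $W_A$, the set $A$ contains a special subset, so (H) applies to it.

The degree is additive over the components of $A$, hence is maximal on each. We apply the theorem on the lowest cell to each component and enlarge the $g_i$ accordingly. This gives a factorization (2.2) satisfying (2.3), with $\deg f_{x',y',z'}=N$. Put $\kappa_i=g_iw_{J_i}$. By n.~2.3 the left descent sets of $\kappa_1,\kappa_2,\kappa_3$ are those of $\lambda,\mu,\bar\mu$. Hence $\kappa_i\in\Lambda$, and (2.2) is the desired factorization.
\end{proof}

Two atoms with the same source are called {\em related} if they are equal or have the same affine colour.

\begin{corol}\label{simple}
If $IC_{\bar\lambda}*IC_\mu$ is not simple, then $\lambda$ and $\mu$ are divisible by related atoms.
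\end{corol}

\begin{proof}
Apply the proposition to a constituent $IC_\nu$ with $\nu\ne\bar\lambda\circ\mu$. If $\kappa_2$ is not a unit, then $\lambda$ and $\mu$ are divisible by a common atom. Otherwise $\nu'\ne\lambda'\circ\mu'$, so $IC_{\lambda'}*IC_{\mu'}$ is not simple. Then $A$ has an affine component on which neither $\lambda'$ nor $\mu'$ is a unit. Both $\lambda$ and $\mu$ are divisible by atoms of this colour.
\end{proof}

\begin{corol}\label{fusion}
Let $\xi$ be an atom of free colour. Then
\[
IC_\xi*IC_\mu\cong
\begin{cases}
IC_{\xi\circ\mu}\oplus IC_\nu&\text{if }\mu=\bar\xi\circ\nu,\\
IC_{\xi\circ\mu}&\text{if $\bar\xi$ does not divide }\mu.
\end{cases}
\]
\end{corol}

\begin{proof}
Apply the proposition with $\lambda=\xi$. An atom of free colour does not lie in $W_A$. Hence $\lambda'$ is a unit, $\nu'=\mu'$, and one of $\kappa_1,\kappa_2$ is a unit. Thus $\nu=\xi\circ\mu$ or $\mu=\bar\xi\circ\nu$. In both cases the multiplicity is one, by Proposition \ref{basic}(ii) and duality.
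\end{proof}

\section{Common multiples of atoms}

\subsection{}
This chapter is devoted to the proof of the following result.

\begin{prop}\label{common}
Two atoms dividing the same element of $\Lambda$ are related or orthogonal.
\end{prop}

We start with the converse.

\begin{lemma}\label{lcm}
Let $\xi\ne\eta$ be related or orthogonal atoms with the same source. There are atoms $\xi',\eta'$, of the same colours as $\xi,\eta$ respectively, such that $\xi\circ\eta'=\eta\circ\xi'$ and this element divides every common multiple of $\xi$ and $\eta$.
\end{lemma}

\begin{proof}
Divisibility is the prefix order, so we have to find the least upper bound of $\xi$ and $\eta$ in that order. It may be computed in any standard parabolic subgroup containing both.

In the orthogonal case this subgroup can be taken to be a direct product. The least upper bound is $\xi^\circ\eta^\circ w_K$, where $K$ is the part of the source outside $A(\xi)\cup A(\eta)$.

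In the related case $\xi$ and $\eta$ correspond to distinct fundamental coweights $\varpi,\varpi'$. The elements having as prefix the longest element of the double coset of $\varpi$ are the alcoves in the sector $w_0(\varpi+\mathcal C)$, where $\mathcal C$ is the dominant chamber. It remains to note that $(\varpi+\mathcal C)\cap(\varpi'+\mathcal C)=\varpi+\varpi'+\mathcal C$.
\end{proof}

\subsection{}
By a {\em vertex} we mean a coset $a=wW_J$ with $J$ special, also viewed as a point of $G/P_J$. Its stabilizer $W_a\subset W$ contains exactly $N$ reflections. For a real root $\alpha$, put $\eps_\alpha(a)=0$ if $w^{-1}\alpha$ is a root of $W_J$; we then say that $\alpha$ vanishes at $a$. Otherwise let $\eps_\alpha(a)=\pm1$ be the sign of $w^{-1}\alpha$. Put
\[
D(a,b)=\{\alpha\mid\eps_\alpha(a)\ne\eps_\alpha(b)\},
\]
and let $V_A$ be the span of the simple roots indexed by $A$.

\begin{lemma}\label{walls}
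Let $\lambda\in\Lambda(I,J)$, $a=W_I$ and $b=\lambda W_J$. Then

{\rm(i)} $|\lambda|=\frac12\sum_{\alpha>0}|\eps_\alpha(a)-\eps_\alpha(b)|$;

{\rm(ii)} the finite set $D(a,b)$ spans $V_{A(\lambda)}$.
\end{lemma}

\begin{proof}
Consider the inversions of $\lambda$, i.e.\ the roots $\alpha>0$ with $\lambda^{-1}\alpha<0$. Since $\lambda$ is longest in its double coset, they are the positive roots which vanish at $a$, vanish at $b$, or have opposite signs at $a$ and $b$. Exactly $N$ positive roots vanish at each vertex. Counting gives (i).

Let $V'\subset V_{S(\lambda)}$ be the span of $D(a,b)$. An inversion either lies in $D(a,b)$ or vanishes at both vertices. In the second case its reflection permutes $D(a,b)$. So the reflections in all inversions preserve $V'$, and they generate $W_{S(\lambda)}$.

It follows that for $s\in S(\lambda)$ either $\alpha_s\in V'$ or $\alpha_s^\vee$ vanishes on $V'$. Thus $A'=\{s\mid\alpha_s\in V'\}$ is a union of components of $S(\lambda)$. Each root in $D(a,b)$ is $W_{S(\lambda)}$-conjugate to a simple root, so $V'=V_{A'}$. A component lies outside $A'$ iff all the inversions belonging to it vanish at both $a$ and $b$. These inversions span the root space of the component. So such a component is contained in $I$ and is of finite type. Conversely, all roots of a component of finite type vanish at $a$ and $b$, by n.~1.3. Hence $A'=A(\lambda)$.
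\end{proof}

Write $|ab|=|[a,b]|$. The next lemma says that a rectangle forces a direct product.

\begin{lemma}\label{rect}
Let $o,a,p,b$ be vertices such that
\[
|op|=|oa|+|ap|=|ob|+|bp|,\qquad|ab|=|ao|+|ob|=|ap|+|pb|.
\]
If $\xi=[o,a]$ and $\eta=[o,b]$ are atoms, then they are orthogonal.
\end{lemma}

\begin{proof}
By Lemma \ref{walls}(i), for every root the numbers $\eps(a),\eps(b)$ lie in the interval with ends $\eps(o),\eps(p)$, and conversely. So these two pairs of numbers coincide up to order. Therefore
\[
D:=D(o,b)=D(a,p),\qquad\text{and}\quad\eps_\alpha(o)=\eps_\alpha(a)\ \text{ for }\alpha\in D. \tag{3.1}
\]

We may assume that $o=W_I$ and $a=\xi W_J$. Put $A=A(\eta)$. The group $W_I$ preserves $V_A$, so $D$ spans $V_A$ by Lemma \ref{walls}(ii). Likewise $D$ spans $\xi V_{A'}$, where $A'=A([a,p])$. Hence $\xi W_{A'}\xi^{-1}=W_A$.

Recall Deodhar's theorem (\cite[Proposition 5.5]{De}, see also \cite[\S3.1]{Kr}): if $A$ is connected of infinite type and $wW_{A'}w^{-1}=W_A$, then $A'=A$ and $w\in W_A\times W_{A^\perp}$. Since $A(\xi)$ is connected, it follows that $A(\xi)\subset A^\perp$ or $A(\xi)\subset A$. We must exclude the second case.

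Suppose $A(\xi)\subset A$. Then $W_o$ and $W_a$ lie in $W_{S(\eta)}$, which acts on $V_A$ with finite kernel. Let $W'$ be generated by the reflections in the roots of $D$ vanishing at $o$. By (3.1), these are also the roots of $D$ vanishing at $a$. The other reflections of $W_o$ fix $o$ and $b$, so they preserve $D$ and normalize $W'$. The other reflections of $W_a$ fix $a$ and $p$, so they do the same.

Thus $W_o$ and $W_a$ both permute the finite set $W'D$, which spans $V_A$. Hence they generate a finite group. This group is conjugate into a spherical parabolic subgroup, so it has at most $N$ reflections. Therefore $W_o=W_a$.

Since $|oa|>0$, some root now has opposite signs at $o$ and $a$. Join the corresponding facets of the Tits cone by a segment, and take the point of the segment where this root vanishes. Only finitely many walls meet the segment, so the stabilizer of the point is a finite parabolic subgroup. It strictly contains $W_o$, contrary to the maximality of $N$.
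\end{proof}

\subsection{Proof of Proposition \ref{common}}
Let $\lambda=\xi\circ\mu=\eta\circ\rho$, where $\xi,\eta$ are atoms which are neither related nor orthogonal. Choose such a $\lambda$ with $|\lambda|$ minimal.

\smallskip
{\sc Step 1.} {\em Let $\theta,\zeta$ be atoms and $|\kappa\circ\zeta|<|\lambda|$. If $\theta$ divides $\kappa\circ\zeta$ but not $\kappa$, then $\theta$ and $\zeta$ have the same colour.}

If $\kappa$ is a unit, then $\theta=\zeta$. Otherwise write $\kappa=\theta_1\circ\kappa_1$ with $\theta_1$ an atom. Then $\theta_1\ne\theta$, and by minimality they are related or orthogonal. Let $\theta_1\circ\theta'$ be their common multiple given by Lemma \ref{lcm}. The atom $\theta'$ has the colour of $\theta$, and it divides $\kappa_1\circ\zeta$ but not $\kappa_1$. We conclude by induction on $|\kappa|$.

\smallskip
{\sc Step 2.} {\em The sheaf $IC_\mu*IC_{\bar\rho}$ is simple.}

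If not, Corollary \ref{simple} gives $\mu=\mu_1\circ\zeta_1$ and $\rho=\rho_1\circ\zeta_2$, where $\bar\zeta_1,\bar\zeta_2$ are related atoms. Put $\lambda_1=\xi\circ\mu_1$ and $\lambda_2=\eta\circ\rho_1$. If $\zeta_1=\zeta_2$, then $\lambda_1=\lambda_2$, contrary to minimality.

So $\zeta_1,\zeta_2$ are distinct and have the same affine colour $c$. Applying Lemma \ref{lcm} to $\bar\lambda$, we get $\lambda_1=\kappa\circ\zeta_2'$ and $\lambda_2=\kappa\circ\zeta_1'$ with atoms $\zeta_i'$ of colour $c$. The atom $\xi$ does not divide $\kappa$, since otherwise both $\xi$ and $\eta$ would divide $\lambda_2$. By Step 1, $\xi$ has colour $c$. By symmetry so does $\eta$. Then $\xi$ and $\eta$ are related, a contradiction.

\smallskip
{\sc Step 3.} Let $o=W_I$, where $I$ is the source of $\lambda$. Let $a,b,p$ be the vertices given by $\xi,\eta,\lambda$ as in Lemma \ref{walls}. Then $[a,p]=\mu$ and $[b,p]=\rho$. Put $\nu=[a,b]$.

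The $P_I$-orbit of the triple $(a,b,p)$ maps onto the orbit of $p$. We estimate its dimension by choosing $a$, $b$ and $p$ in turn. By (2.6),
\begin{align*}
|\lambda|&\le|\xi|+\dim F^{\bar\xi}_{\nu\bar\eta}+\dim F^\nu_{\mu\bar\rho}\\
&\le|\xi|+\tfrac12(|\nu|+|\eta|-|\xi|)+\tfrac12(|\mu|+|\rho|-|\nu|)=|\lambda| .
\end{align*}
So equality holds in both applications of (2.6). Using duality, we find that $IC_\nu$ occurs both in $IC_{\bar\xi}*IC_\eta$ and in $IC_\mu*IC_{\bar\rho}$. The first convolution is simple by Corollary \ref{simple}, and the second by Step 2. Hence $|\nu|=|\xi|+|\eta|=|\mu|+|\rho|$.

The vertices $o,a,p,b$ now satisfy the assumptions of Lemma \ref{rect}. So $\xi$ and $\eta$ are orthogonal, a contradiction. \qed

\begin{corol}\label{front}
Suppose an atom $\eta$ divides a composite of atoms $\xi_1\circ\cdots\circ\xi_k$. Then some $\xi_i$ is not orthogonal to $\eta$, and the first such $\xi_i$ has the colour of $\eta$.
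\end{corol}

\begin{proof}
If $\xi_1$ is not orthogonal to $\eta$, they are related. Otherwise Lemma \ref{lcm} gives an atom of the colour of $\eta$ dividing $\xi_2\circ\cdots\circ\xi_k$, and we use induction.
\end{proof}

\section{Construction of the equivalence}

We first construct, for each colour $c$, functors $\Phi_c:\Rep_c(I,J)\to\PP_{A_c}(I,J)$. They will take tensor product to convolution, compatibly with associativity, and the simple object with label $\lambda$ to $IC_\lambda$.

\subsection{}
Let $c$ be an affine colour. If $A_c$ is untwisted, the varieties $G/P_J$ for the diagram $A_c$ are the components of the affine Grassmannian of the adjoint group. We obtain $\Phi_c$ by restricting the equivalence (0.1) of \cite{Gi,MV} to pairs of components.

The twisted case reduces to this one. Pull-back to $G/B$ is fully faithful on perverse sheaves. It takes $*$ to the lowest perverse cohomology of the convolution on $G/B$. So the categories $\PP_{A_c}(I,J)$ and their convolution are determined by the monoidal category of semisimple $B$-equivariant complexes on $G/B$. Equivariant cohomology identifies the latter with the category of Soergel bimodules \cite[\S3]{BY}, which depends only on the $W_{A_c}$-module $\mathfrak h$.

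A twisted diagram with at least three nodes is a tree. Its Cartan matrix is conjugate, by a positive diagonal matrix, to the untwisted one with the same Coxeter graph. Hence the two modules $\mathfrak h$ are isomorphic.

\subsection{}
Let $c=\{\xi,\bar\xi\}$ be a free colour. Let $\mathcal T$ be the additive Karoubi envelope of the category of non-crossing matchings with loop value $d$. The strands are unoriented in case (a) of n.~1.4 and oriented in case (b). The chosen evaluations and coevaluations let these diagrams act on the convolutions of $IC_\xi$ and $IC_{\bar\xi}$.

Put $[0]=0$, $[1]=1$ and $[k+1]=d[k]-[k-1]$. We recall the standard facts on $\mathcal T$ \cite{We,Ba,Bi2}. If $[1],\dots,[k]$ are non-zero, the Jones--Wenzl idempotent $p_k$ is defined, its closure equals $[k+1]$, and $p_1\otimes p_{k-1}\cong p_k\oplus p_{k-2}$. If $[k]\ne0$ for all $k\ge1$, then $\mathcal T$ is semisimple. Its simple objects $U_x$ are indexed by the words $x$ in $\xi,\bar\xi$, the two symbols being identified in case (a). Here $U_x$ is the product of the Jones--Wenzl idempotents of the maximal alternating subwords of $x$. Finally,
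\[
U_\xi\otimes U_x\cong U_{\xi x}\oplus U_y\ \text{ if }x=\bar\xi y,\qquad U_\xi\otimes U_x\cong U_{\xi x}\ \text{ otherwise}, \tag{4.1}
\]
and likewise for $\bar\xi$.

\begin{lemma}
One has $[k]\ne0$ for all $k\ge1$.
\end{lemma}

\begin{proof}
Suppose $[1],\dots,[k]\ne0$. Let $p_k$ act on an alternating convolution of $k$ factors. By Corollary \ref{fusion} and induction, its image is the simple object $M=IC_{\xi\circ\bar\xi\circ\cdots}$. The closure of $p_k$ is a composite $1\to M*M^*\to1$ of a coevaluation and an evaluation. Both maps are non-zero, and the unit occurs once in the semisimple object $M*M^*$. Hence $[k+1]\ne0$.
\end{proof}

The matrices $E$ and $F$ of n.~1.4 define pairings on $\C^n$ with loop value $d$, hence a fibre functor on $\mathcal T$. The category $\mathcal T$ is generated by its cups and caps, so the Hopf algebra of this functor has the presentation given for $H_c$. By Tannaka duality, $H_c$ is cosemisimple and $\mathcal T$ is its category of comodules. The action of the diagrams now defines $\Phi_c$.

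In case (b) the atoms $\xi$ and $\bar\xi$ are neither related nor orthogonal. So, by Proposition \ref{common}, $\bar\xi$ divides the composite of a word only if the word begins with $\bar\xi$. Thus in both cases Corollary \ref{fusion} agrees with (4.1). By induction, $\Phi_c(U_x)$ is the simple sheaf labelled by the composite of $x$.

\subsection{}
For a path $\bw$, let $[\bw]$ be the tensor product of its letters in $\Rep(G^\vee)$. Let $\langle\bw\rangle$ be the convolution of their images under the $\Phi_c$ and (1.3).

A merger induces isomorphisms of both objects. So does a shuffle. On comodules it is the flip of tensor factors. On sheaves, the convolutions in either order are canonically the external product on the product of the flag varieties of $A_c$ and $A_{c'}$. In both settings shuffles are natural, involutive and compatible with mergers, and they satisfy the braid relations. Hence paths that differ by shuffles give canonically isomorphic objects.

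Any path can be decomposed into reduced ones by shuffling, merging, splitting letters into simple summands and erasing trivial letters. This procedure decomposes $[\bw]$ and $\langle\bw\rangle$ with the same multiplicities.

\begin{prop}\label{list}
Let $\bw$ run through the reduced paths from $I$ to $J$, up to shuffles. Then the $[\bw]$ are the simple objects of $\Rep(I,J)$, and the $\langle\bw\rangle$ are the simple objects of $\PP(I,J)$. Neither list has repetitions.
\end{prop}

\begin{proof}
For comodules this is the usual normal form in a graph product; cf.\ \cite{CF}. Write $H_c=\C\oplus\bar H_c$, where $\bar H_c$ is the sum of the non-trivial simple subcoalgebras. Let $M$ be the direct sum of the spaces $\bar H_{c_1}\otimes\cdots\otimes\bar H_{c_k}$ over the reduced sequences of colours, up to shuffles. Multiplication maps $M$ onto $\C[G^\vee]$.

For each $c$ we have $M=H_c\otimes M_c$, where $M_c$ is the sum over the sequences which cannot be shuffled to begin with $c$. So $H_c$ acts on $M$, and the actions of orthogonal colours commute. Acting on $1\in M$ gives an inverse to multiplication. Thus $\C[G^\vee]\cong M$ is a direct sum of matrix coalgebras, one for each reduced word in simple comodules. A simple letter and its source determine its target, so the first assertion follows.

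Now let $\bw$ be reduced, with labels $\lambda_1,\dots,\lambda_k$, and put $\mu=\lambda_2\circ\cdots\circ\lambda_k$. By induction $\langle\bw\rangle=IC_{\lambda_1}*IC_\mu$. Suppose this is not simple. By Corollary \ref{simple}, $\bar\lambda_1$ and $\mu$ are divisible by atoms of the same colour $c$. By Corollary \ref{front}, the first letter has colour $c$, and so does the next letter which is not orthogonal to $c$. This is impossible in a reduced path. Hence
\[
\langle\bw\rangle=IC_{\lambda_1\circ\cdots\circ\lambda_k}.
\]
In particular, $\langle\bw\rangle$ is the unit only if $\bw$ is empty.

Let $\bv,\bw$ be reduced paths, and let $\bv^*$ be the reversed path of dual letters. By duality, $\dim\Hom(\langle\bv\rangle,\langle\bw\rangle)$ is the multiplicity of the empty path in the decomposition of $\bv^*\bw$. So is $\dim\Hom([\bv],[\bw])$. Hence there are no repetitions among the sheaves. Finally, each $IC_\lambda$ occurs in a convolution of atoms, hence in some $\langle\bw\rangle$ with $\bw$ reduced.
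\end{proof}

\subsection{Proof of Theorem \ref{main}(i),(ii)}
By Proposition \ref{list} there are linear equivalences $\Phi:\Rep(I,J)\to\PP(I,J)$ with $\Phi[\bw]=\langle\bw\rangle$ for reduced $\bw$, compatible with shuffles. They satisfy (ii). It remains to give $\Phi$ a tensor structure.

Let $\bw$ be a reduced path which cannot be shuffled to begin with the colour $c$. For letters $V$ of colour $c$ there is a unique natural isomorphism
\[
\eta_V:\Phi(V\otimes[\bw])\to\Phi_c(V)*\langle\bw\rangle
\]
which is the identity for simple $V$. Every simple comodule $M$ has the form $V\otimes[\bw]$, uniquely up to shuffles, with $V$ simple and possibly trivial. For a letter $U$ of colour $c$, define
\[
\theta_U(M):\Phi(U\otimes M)\xrightarrow{\ \eta_{U\otimes V}\ }\Phi_c(U\otimes V)*\langle\bw\rangle\cong\Phi_c(U)*\Phi_c(V)*\langle\bw\rangle\xrightarrow{\ \eta_V^{-1}\ }\Phi_c(U)*\Phi(M),
\]
and extend it additively in $M$. It is natural in $U$ and $M$. By naturality the same formula holds for arbitrary $V$.

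The isomorphisms $\theta$ are compatible with mergers, by the associativity of $\Phi_c$. To check compatibility with shuffles, let $U,U'$ have orthogonal colours $c,c'$. A simple $M$ can be written as $V\otimes V'\otimes[\bw]$, where $V,V'$ have colours $c,c'$ and $\bw$ can begin with neither colour. As above, there is an isomorphism
\[
\Phi(V\otimes V'\otimes[\bw])\cong\Phi_c(V)*\Phi_{c'}(V')*\langle\bw\rangle,
\]
natural in both $V$ and $V'$. In terms of it, $\theta_U$ merges $U$ with $V$, and $\theta_{U'}$ shuffles $U'$ past $V$ and merges it with $V'$. These two operations commute, because shuffles are compatible with mergers.

For any path $\bv$, composing the $\theta_U$ over its letters gives
\[
\theta_\bv(M):\Phi([\bv]\otimes M)\to\langle\bv\rangle*\Phi(M).
\]
Put
\[
\Theta_{\bv,M}=\bigl(\theta_\bv(1)^{-1}*\mathrm{id}\bigr)\circ\theta_\bv(M)\ :\ \Phi([\bv]\otimes M)\to\Phi[\bv]*\Phi(M).
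\]
This is natural with respect to shuffles, mergers and morphisms of letters. Those operations decompose each $[\bv]$ into simple objects, so they generate all morphisms between the objects $[\bv]$. Hence $\Theta$ extends to a natural isomorphism $\Phi(L\otimes M)\cong\Phi(L)*\Phi(M)$.

Finally, consider the two isomorphisms $\Phi([\bv]\otimes[\bv']\otimes M)\to\Phi[\bv]*\Phi[\bv']*\Phi(M)$ obtained from $\Theta$. By construction both are equal to
\[
\bigl(\theta_\bv(1)^{-1}*\theta_{\bv'}(1)^{-1}*\mathrm{id}\bigr)\circ\theta_{\bv\bv'}(M).
\]
Thus $\Theta$ is compatible with associativity. \qed

\subsection{Proof of Theorem \ref{main}(iii)}
The categories are semisimple, so it suffices to compare dimensions. Put $h(M)=\dim H^\bullet(M)$. The cohomology of $IC_\lambda$ lies in degrees congruent to $|\lambda|$ modulo $2$. By (2.6), every constituent $IC_\nu$ of $IC_\lambda*IC_\mu$ has $|\nu|\equiv|\lambda|+|\mu|$. Since Euler characteristics multiply under convolution, so does $h$.

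For $\lambda\in\Lambda(I,J)$, the number $|W_J|\,h(IC_\lambda)$ is the sum over $y$ of the values $P_{y,\lambda}(1)$ of the Kazhdan--Lusztig polynomials. This sum is unchanged when $\lambda$ is inverted. Hence
\[
|W_J|\,h(IC_\lambda)=|W_I|\,h(IC_{\bar\lambda}).
\]
Dual comodules have equal dimensions, so the condition in (iii) is necessary.

Suppose the condition holds. Then $h(IC_\xi)=h(IC_{\bar\xi})=n$ for each free colour. By (4.1), $h(\Phi U)=\dim U$ for all letters $U$ of free colour. For letters of affine colour this equality is part of (0.1). By multiplicativity it holds for all reduced paths. \qed

\end{document}
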